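\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{quest}[thm]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{\mathcal{B}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}

\begin{document}

\title{Newhouse Phenomena in Soft Sinai Billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We replace the walls of a dispersing billiard on the two-torus by a smooth repulsive potential, concentrated in a layer of width $\e$. For every table, and every finite range profile with a convexity property at its edge, homoclinic tangencies are dense in a whole interval $0<\e<\e_0$. The flow has KAM islands, and so is not ergodic, for an open and dense set of $\e$ in that interval. This proves, in a stronger form, the conjecture of Turaev and Rom-Kedar that every such billiard is a limit of non-ergodic smooth Hamiltonian flows. The result applies to two soft disks on a torus, whatever their diameter.
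\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Our subject is the family of Hamiltonians
\begin{equation}\label{e.H}
H_\e(q,p)=\tfrac12\abs{p}^2+W\Big(\frac{\rho(q)}{\e}-a\Big),\qquad q\in\mathbb{T}^2,\quad p\in\R^2,
\end{equation}
which model a particle scattered by convex obstacles. They arise in kinetic theory, where the obstacle is a second particle, and in the study of the Lorentz gas. We first explain the notation and recall what is known.

A \emph{dispersing table} $Q$ is obtained from a flat torus $\mathbb{T}^2$ by removing the interiors of finitely many (at least one) disjoint closed disks, the \emph{scatterers}, whose boundaries are $C^\infty$ and have positive curvature. The horizon may be finite or infinite. In \eqref{e.H}, $\rho$ is the signed distance to $\partial Q$, positive inside $Q$, and $a$ is any real constant. The \emph{profile} $W$ is a $C^\infty$ function on a half-line $[s_0,\infty)$, $s_0<0$, such that
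\begin{equation}\label{e.W}
\begin{gathered}
W(s_0)>\tfrac12,\qquad W'<0\ \text{ on }[s_0,0),\qquad W=0\ \text{ on }[0,\infty),\\
W'''\le 0\ \text{ near }0 .
\end{gathered}
\end{equation}
An example is $W(s)=e^{1/s}$ for $s<0$. The last condition implies that $W$ is convex near $0$. For small $\e>0$ the level $\Sigma_\e=\{H_\e=\frac12\}$ is a smooth compact three-manifold. We call the flow on $\Sigma_\e$ the \emph{soft billiard}. It tends to the billiard flow in $Q$ as $\e\to0$.

Sinai proved that the billiard flow is ergodic \cite{Si}. When there is one circular scatterer, this is Boltzmann's ergodic hypothesis for two hard disks. Physical interactions are not hard, so one asks whether ergodicity survives for $\e>0$. It does for several classes of repulsive potentials whose force jumps at the edge of the support \cite{Ku,DL,BT}.

For smooth potentials there is an obstruction, found by Donnay \cite{Do1,Do2} and by Turaev and Rom-Kedar \cite{TR,RT1}. An orbit that grazes a scatterer is focused by the outer part of the potential. Donnay used this to produce elliptic islands in special configurations, including systems of two particles. Turaev and Rom-Kedar showed that a periodic or homoclinic billiard orbit tangent to $\partial Q$ generates islands when the table and $\e$ are varied together. They proposed the following (see also the survey \cite{RT2}).

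\begin{conj}[Turaev, Rom-Kedar \cite{TR}]\label{conj}
Arbitrarily close to every planar dispersing billiard there are smooth Hamiltonian flows that are not ergodic.
\end{conj}

Other known sources of islands are corners \cite{TR2} and interactions of long range \cite{RT3}. To our knowledge, no earlier result produces islands in the family \eqref{e.H} for an arbitrary table, even along a sequence $\e\to0$.

\subsection{The main result (Theorem \ref{t.main})}

Take a shortest segment joining two distinct scatterers in the universal cover. It is a hyperbolic periodic orbit of the billiard, and we write $\gamma_\e$ for its continuation to the soft billiard. An elliptic periodic orbit is \emph{generic} if it has no resonance of order at most four and its first Birkhoff coefficient is nonzero. By Moser's theorem such an orbit is surrounded by invariant tori. We call the solid tori they bound \emph{islands}.

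\begin{thm}\label{t.main}
For every dispersing table, every $a\in\R$ and every profile satisfying \eqref{e.W}, there is $\e_0>0$ for which the following statements hold.
\begin{enumerate}\itemsep0.4em
\item For a dense set of $\e\in(0,\e_0)$, the orbit $\gamma_\e$ has a quadratic homoclinic tangency that unfolds with nonzero speed in $\e$.
\item For an open and dense set of $\e\in(0,\e_0)$, the soft billiard has a generic elliptic periodic orbit. In particular it is not ergodic.
\item For a residual set of $\e\in(0,\e_0)$, infinitely many generic elliptic orbits accumulate on $\gamma_\e$, and the homoclinic class of $\gamma_\e$ has Hausdorff dimension three.
\end{enumerate}
\end{thm}

Part (2) proves Conjecture \ref{conj} for the tables considered here. It gives more, since neither the table nor the profile is perturbed, and since it shows that no soft billiard \eqref{e.H} with $\e<\e_0$ is stably ergodic.

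\begin{cor}\label{c.disks}
Let two particles of unit mass on $\mathbb{T}^2$ interact through the potential $W\big((\abs{q_1-q_2}-R)/\e-a\big)$, where $R>0$ is less than half the length of the shortest closed geodesic. Fix the center of mass, zero total momentum and energy $\frac12$. For an open and dense set of sufficiently small $\e$, the motion is not ergodic.
\end{cor}

\subsection{Comparison with the Fibonacci trace map}

The strategy comes from Yessen's work on the Fibonacci trace map \cite{Ye}. That map is hyperbolic on the Cayley cubic away from four conic points. The orbits that avoid a small neighborhood of these points form very thick hyperbolic sets, which survive when the cubic is smoothed. The smoothing folds the unstable leaves, and the gap lemma of Newhouse \cite{Ne} places a tangency on the fold for \emph{every} small value of the parameter. Here the billiard replaces the Cayley cubic, and the grazing collisions replace the conic points. Thus we do not need a grazing periodic orbit, because thickness supplies the tangencies.

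Two steps of \cite{Ye} do not carry over. First, thickness is obtained there from a Markov partition of a linear map. The billiard map is discontinuous along curves and has unbounded derivative. We use instead a notion of thickness that asks most points to be good at most scales, and we derive it from the growth lemma. The resulting nested interval argument is related to Schmidt's game \cite{Sc} and to the recurrent compact sets of Moreira and Yoccoz \cite{MY}.

Second, the tangencies in \cite{Ye} unfold quickly because orbits spend a long time near the singularity. A grazing passage is short, and the leading term of the unfolding speed might vanish identically. We show that in that case the motion of the fold itself takes over. The reason is that $W$ is flat at $0$, so the depth of the fold in the layer tends to zero more slowly than any power of $\e$.

\subsection{Some remaining questions}

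Theorem \ref{t.main} does not show that the non-ergodic parameters have full measure.

\begin{quest}
Is the soft billiard ergodic for a set of small $\e$ of positive measure?
\end{quest}

Our proof is two-dimensional and uses the finite range of $W$.

\begin{quest}
Does Corollary \ref{c.disks} hold for three or more particles, or for profiles with a rapidly decaying tail?
\end{quest}

\section{Proof of Theorem \ref{t.main}}

The letters $c$ and $C$ denote positive constants that do not depend on $\e$. The number $\e_0$ will be decreased finitely many times.

\subsection{Construction of thick sets of hyperbolic orbits}\label{s.thick}

Let $M=\partial Q\times[-\frac\pi2,\frac\pi2]$ be the space of outgoing unit vectors, with the usual coordinates $(r,\varphi)$. The billiard map $T$ preserves $\omega=\cos\varphi\,dr\wedge d\varphi$. It is smooth on the open set $M^\circ$ of those $y$ for which neither $y$ nor $Ty$ is grazing. Write $\kappa$ for the curvature of $\partial Q$ and $\tau_{\min}$ for the shortest free path.

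A tangent vector is \emph{increasing} if $dr\,d\varphi\ge0$, and \emph{decreasing} if $dr\,d\varphi\le0$. It is \emph{unstable} if
\[
\kappa_{\min}/2\le d\varphi/dr\le\kappa_{\max}+2/\tau_{\min},
\]
and \emph{stable} if $-d\varphi/dr$ lies in this range. Curves are called stable or unstable according to their tangent vectors.

The lines $\abs\varphi=\frac\pi2-k^{-2}$, $k\ge k_0$, cut $M$ into \emph{homogeneity strips}. Let $Y$ be an unstable curve in one strip. The \emph{H-components} of $T^nY$ are the maximal smooth subcurves each of whose preimages of order $0,\dots,n$ lies in one strip. For $y\in Y$, let $r_n(y)$ be the distance from $T^ny$ to the ends of its H-component, measured along that component. Let $J_n(y)$ be the expansion of $T^n$ along $Y$ at $y$.

We use the following standard facts. For (B1)--(B5) see \cite[Chapters 4 and 5]{CM}, and also \cite{Ch,DZ}, which treat both kinds of horizon. Fact (B6) is the crossing property that follows from mixing; see \cite{BSC} and the construction of the magnet in \cite[Chapter 7]{CM}. In (B2)--(B4), $B$ is any sufficiently large constant, $Y$ has curvature at most $B$, and the other constants depend on $B$.

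\begin{enumerate}\itemsep0.4em
\item[(B1)] $DT$ sends increasing vectors to vectors with slope in $[\kappa_{\min},\kappa_{\max}+1/\tau_{\min}]$. There is $\Lambda>1$ such that $\abs{DT^nv}\ge c\Lambda^n\abs v$ for unstable $v$. The symmetric statements hold for $T^{-1}$. If the forward orbit of $y$ stays in $M^\circ$, exactly one direction at $y$ has all its images decreasing. It is the \emph{stable direction}.
\item[(B2)] There is $n_0$ such that $T^nY$ has curvature at most $B/2$ for $n\ge n_0$.
\item[(B3)] If $T^ny$ and $T^nz$ lie in one H-component, then
\[
\abs{\log J_n(y)-\log J_n(z)}\le C\,\mathrm{dist}(T^ny,T^nz)^{1/3}.
\]
\item[(B4)] (Growth lemma.) There is $\vartheta<1$ such that, for all $n\ge0$ and $\sigma>0$, the set $\{y\in Y: r_n(y)<\sigma\}$ has length at most $C(\vartheta^n+\abs Y)\sigma$.
\item[(B5)] If an unstable curve lies in $M^\circ$, a point at distance $l$ from its ends is at distance at least $cl$ from $M\setminus M^\circ$. This holds because the singularity curves are decreasing and continue to $\partial M$.
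\item[(B6)] Given a $C^1$ unstable curve and a stable curve, a smooth piece of some forward image of the first crosses the second.
\end{enumerate}

We also need the bound
\begin{equation}\label{e.step}
J_n(y)/J_{n-1}(y)\le C\,r_n(y)^{-2}.
\end{equation}
To see it, let $\varphi_n$ be the angle of the $n$th collision and $\tau$ the preceding free path. The left side is at most $C\tau/\cos\varphi_n$. Long flights follow corridors and end near grazing, with $\tau\le C\cos^{-2}\varphi_n$. The width of the strips gives $r_n\le C\cos^{3/2}\varphi_n$. These three inequalities imply \eqref{e.step}.

Now let the particle approach a scatterer along a line that meets $\partial Q$ transversally. Let $y\in M$ be the vector into which the billiard would reflect this line. Let $S_\e(y)\in M$ be the vector that spans the line along which the soft billiard actually leaves. Put
\[
T_\e=S_\e\circ T,\qquad X_\e=(\partial_\e S_\e)\circ S_\e^{-1}.
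\]
On any compact subset of $M^\circ$, and for small $\e$, the map $T_\e$ takes one free flight of the soft billiard to the next. It therefore preserves $\omega$.

\begin{lem}\label{l.soft}
On compact subsets of the interior of $M$, the map $S_\e(y)$ is jointly smooth in $y$ and in small $\e\ge0$, with $S_0=\mathrm{id}$. Moreover $X_0=\xi(\varphi)\partial_r$, where $\xi(\varphi)\cos\varphi$ is bounded on $(-\frac\pi2,\frac\pi2)$.
\end{lem}

\begin{proof}
In the coordinates $(r,\rho)$ the kinetic energy is $\frac12p_\rho^2+\frac12p_r^2(1+\kappa\rho)^{-2}$. Put $\rho=\e(a+s)$ and divide time by $\e$. The equations of motion become
\[
\dot s=p_\rho,\qquad \dot p_\rho=-W'(s)+O(\e),\qquad \dot r=\e p_r+O(\e^2),\qquad \dot p_r=O(\e^2),
\]
and the right sides are smooth at $\e=0$. For $\e=0$, an orbit that enters $s<0$ with $p_\rho=-\cos\varphi$ leaves transversally after the time
\[
t(\varphi)=2\int_{s_\varphi}^0\frac{ds}{\sqrt{\cos^2\varphi-2W(s)}},\qquad W(s_\varphi)=\tfrac12\cos^2\varphi .
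\]
This proves smoothness. The same equations with $W=0$ prolong the two lines from $\rho=\e a$ to $\partial Q$, where $p_r=\pm\sin\varphi$. Hence $\varphi$ changes by $O(\e^2)$, and $\xi=\pm(t(\varphi)-2a/\cos\varphi)\sin\varphi$. Near grazing, convexity gives $W(s)\le(s/s_\varphi)W(s_\varphi)$ on $[s_\varphi,0]$. So $t(\varphi)\cos\varphi\le4\abs{s_\varphi}$ there, and $t$ is continuous elsewhere.
\end{proof}

Fix a large $B$. Call a smooth curve $w:[-1,1]\to M$ \emph{$\delta$-admissible} if it is unstable, lies in the interior of one strip, has curvature at most $B$, and satisfies
\[
\abs{w'}\ge\delta,\qquad \big|\log\abs{w'(u)}-\log\abs{w'(v)}\big|\le\abs{u-v}^{1/3}.
\]
The speed of such a curve varies by a factor less than $4$. Write $w_{u,t}(v)=w(u+e^{-t}v)$ for $v\in[-1,1]$.

\begin{lem}\label{l.scales}
For every sufficiently small $\delta>0$ there are $\Theta>0$, $\e_0>0$ and a compact set $K\subset M^\circ$ with the following properties. Let $\e<\e_0$ and let $w$ be $\delta$-admissible.
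\begin{enumerate}
\item[(a)] For all $(u,t)\in[-1,1]\times[1,\Theta+1]$ outside a set of area at most $\Theta/40$, the curve $w_{u,t}$ is defined, and there is $n\ge1$ such that $T_\e^jw_{u,t}$ lies in $K$ for $0\le j<n$ and $T_\e^nw_{u,t}$ is $\delta$-admissible.
\item[(b)] Some point of $w$ has a forward $T_\e$-orbit that stays in $K$ and converges to $\gamma_\e$.
\end{enumerate}
\end{lem}

\begin{proof}
We prove (a) for $T$ with room to spare, and then perturb. Let $\sigma$ be small and $\delta\le\sigma^4$. Put
\[
d_n(u)=\abs{(T^nw)'(u)},\qquad r_n(u)=r_n(w(u)),\qquad N=\lceil2\Theta/\log\Lambda\rceil .
\]
These functions are defined outside a countable set. By (B1), $d_Ne^{-\Theta-1}\ge8\delta$ when $\Theta$ is large. So for each $(u,t)$ there is a first $n=n(u,t)\le N$ with $d_n(u)e^{-t}\ge8\delta$.

Discard the pairs with $t\le C+\abs{\log\delta}$, where $C$ is so large that the remaining pairs have $n\ge1$ and $e^{-t}\le1/64$. Discard also the pairs with $n\le n_0$ or $r_n(u)<\sigma$. We estimate the discarded area. For fixed $u$ and $n\ge1$, the set of $t$ with $n(u,t)=n$ has length at most
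\[
\log^+(d_n/d_{n-1})\le C+2\abs{\log r_n(u)},
\]
by \eqref{e.step}. By (B4), the set $\{u:r_n(u)<z\}$ has length at most $C(1+\vartheta^n/\delta)z$ for every $z>0$. Integrating in $u$ and summing over $n\le N$, we find that the discarded area is at most
\[
C_\delta+C\Theta\,\sigma\abs{\log\sigma},
\]
where $C$ is independent of $\sigma,\delta,\Theta$, and $C_\delta$ is independent of $\Theta$. Choose $\sigma$ with $C\sigma\abs{\log\sigma}<1/80$. Given $\delta\le\sigma^4$, choose $\Theta>80C_\delta$. The discarded area is then less than $\Theta/40$.

Consider a remaining pair and put $\eta=e^{-t}$. The minimality of $n$ and \eqref{e.step} give
\[
8\delta\le d_n(u)\eta\le C\delta\sigma^{-2}\le C\sigma^2 .
\]
By (B3), the speed of $T^nw$ is comparable to $d_n(u)$ on the whole H-component. Since $r_n(u)\ge\sigma$ and $\sigma$ is small, the interval $[u-2\eta,u+2\eta]$ lies in $[-1,1]$ and is mapped into that component, at distance at least $\sigma/2$ from its ends. The curve $T^nw_{u,t}$ therefore has these properties:
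\begin{itemize}
\item it is at distance at least $c\sigma$ from the boundary of its strip;
\item its slope lies in the smaller interval of (B1), and its curvature is at most $B/2$;
\item the logarithm of its speed has H\"older constant at most $\eta^{1/3}+C\sigma^{2/3}\le\frac12$;
\item its speed is at least $8\delta e^{-1/2}\ge2\delta$.
\end{itemize}
For $j<n$, the curve $T^jw$ has speed at least $c\delta$ on $[u-2\eta,u+2\eta]$ and lies in $M^\circ$ there. By (B5), $T^jw_{u,t}$ is at distance at least $c\delta e^{-\Theta}$ from $M\setminus M^\circ$. Thus all these curves lie in one compact set $K_0\subset M^\circ$.

Let $K$ be a compact neighborhood of $K_0$ in $M^\circ$. By Lemma \ref{l.soft}, $T_\e\to T$ in $C^3$ on $K$. At most $N$ iterates are involved, the curves $w$ have bounded speed and curvature, and each condition of admissibility holds with a uniform margin. This proves (a) for small $\e$.

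For (b), the closure of the set of $\delta$-admissible curves is compact in the $C^1$ topology and consists of unstable curves. By (B6), each of them has an image that crosses a small local stable manifold of $\gamma_0$. The crossing is transversal, and it involves a finite orbit segment in $M^\circ$. It therefore persists when the curve and the map are perturbed. Finitely many such segments suffice by compactness, and we enlarge $K$ to contain neighborhoods of them and of $\gamma_0$.
\end{proof}

We apply the lemma to the lines tangent to one scatterer $\B$ in the universal cover. Let
\[
e(\alpha)=(\cos\alpha,\sin\alpha),\qquad \nu(\alpha)=(-\sin\alpha,\cos\alpha),
\]
and let $q(\alpha)$ be the point of $\partial\B$ with outer normal $\nu(\alpha)$. Denote by $(\alpha,b)$ the line through $q(\alpha)+b\nu(\alpha)$ with direction $e(\alpha)$. It is tangent to $\B$ when $b=0$ and misses $\B$ when $b>0$. The invariant area form on lines is $d\alpha\wedge db$. Along the pencil of lines through a point $z$ we have
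\begin{equation}\label{e.pencil}
db/d\alpha=\langle q(\alpha)-z,\,e(\alpha)\rangle .
\end{equation}

Follow the line $(\alpha,b)$ forward from $q(\alpha)+b\nu(\alpha)$, ignoring $\B$. Let $F^+(\alpha,b)\in M$ be the outgoing vector at the first billiard collision. Define $F^-(\alpha,b)$ in the same way for the reversed line, and put $F^\pm_\e=S_\e\circ F^\pm$. By reversibility, the forward $T_\e$-orbit of $F_\e^-(\alpha,b)$ describes the past of a particle arriving along $(\alpha,b)$.

Let $Z$ be the set of $\alpha$ for which the forward $T$-orbits of both points $F^\pm(\alpha,0)$ stay in $M^\circ$ and avoid the boundaries of the strips. The curves $\alpha\mapsto F^\pm(\alpha,0)$ are piecewise smooth and unstable, so the complement of $Z$ is countable.

Take $\alpha_0\in Z$ and a small $r_0>0$. Both will be specified in Section \ref{s.unfold}, in terms of $Q$, $W$ and $a$ only. Near $(\alpha_0,0)$ the maps $F^\pm$ are local diffeomorphisms. Choose $B$ larger than twice the curvature of the two curves above near $\alpha_0$. If $r_0$, then $\delta$, and then $\e$ are small, the curves
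\[
v\mapsto F_\e^\pm(x+r_0v,0),\qquad \abs{x-\alpha_0}\le r_0,
\]
are $\delta$-admissible. Fix such a $\delta$, and take $\Theta$ and $K$ from Lemma \ref{l.scales}.

Put $I=[\alpha_0-2r_0,\alpha_0+2r_0]$. Let $\mathcal C_\e^\pm$ be the closure of the set of $x\in I$ for which the forward $T_\e$-orbit of $F^\pm_\e(x,0)$ stays in $K$ and converges to $\gamma_\e$. Call a pair $(x,r)$ with $[x-r,x+r]\subset I$ \emph{$\pm$-good} if some iterate of the curve $v\mapsto F_\e^\pm(x+rv,0)$ is $\delta$-admissible and all earlier iterates lie in $K$. Lemma \ref{l.scales} now gives the form of thickness that we need.

\begin{prop}\label{p.thick}
For $\e<\e_0$ and either sign, the following hold.
\begin{enumerate}
\item The pair $(x,r_0)$ is $\pm$-good whenever $\abs{x-\alpha_0}\le r_0$.
\item If $(x,r)$ is $\pm$-good, then so is $(x',re^{-t})$ for all $(x',t)\in[x-r,x+r]\times[1,\Theta+1]$ outside a set of area at most $r\Theta/40$.
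\item If $(x,r)$ is $\pm$-good, then $[x-r,x+r]$ meets $\mathcal C_\e^\pm$.
\end{enumerate}
\end{prop}

\subsection{Proof of Theorem \ref{t.main}, (1)}

Section \ref{s.prep} describes the stable and unstable leaves near $\B$ and the passage through the edge of the potential. We then suppose that two leaves touch after this passage. We show in Section \ref{s.order} that the tangency is quadratic, and in Section \ref{s.unfold} that it unfolds. In Section \ref{s.exist} we find such leaves for every small $\e$.

\subsubsection{Leaves and grazing passages}\label{s.prep}

For small $\e$, the area-preserving map $T_\e$ sends the cone of increasing vectors strictly into itself on a neighborhood of $K$. It is therefore uniformly hyperbolic along the orbits that stay there, uniformly in $\e$. We use the stable manifold theorem with parameters; see \cite[Appendix 1]{PT}.

For $x\in\mathcal C_\e^\pm$, pull back by $F_\e^\pm$ the local stable manifold of $F^\pm_\e(x,0)$. We call the result the \emph{leaf} of $x$. It has a smooth continuation to nearby values of $\e$, defined by requiring that its orbits stay near the orbit of $F^\pm_\e(x,0)$. Leaves with sign $+$ are stable for the flow, and leaves with sign $-$ are unstable.

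\begin{lem}\label{l.leaves}
There is $L>1$ such that the following holds for small $\e$. The leaf of $x\in\mathcal C^\pm_\e$ contains a graph $\alpha=A_x^\pm(b,\e)$, $\abs b\le\sqrt\e$, with $A_x^\pm(0,\e)=x$ and
\begin{equation}\label{e.slopes}
1/L\le\partial_bA_x^-\le L,\qquad 1/L\le-\partial_bA^+_x\le L .
\end{equation}
With its continuation in $\e$, this function has uniformly bounded derivatives of order at most three, and depends continuously on $x$ in the $C^2$ topology. For $x\ne x'$ in $\mathcal C_\e^\pm$,
\begin{equation}\label{e.hol}
\frac12\le\frac{A^\pm_{x'}(b,\e)-A^\pm_x(b,\e)}{x'-x}\le2 .
\end{equation}
\end{lem}

\begin{proof}
The stable direction is decreasing. By the mirror equation, a decreasing vector at a collision comes from a beam that would focus beyond the collision point, at distance at most $1/\kappa_{\min}$. With \eqref{e.pencil} and Lemma \ref{l.soft} this gives \eqref{e.slopes}, where $L$ depends only on the table and on $\alpha_0$. The size and regularity of the leaves come from the stable manifold theorem.

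If $\abs{x-x'}\ge4L\sqrt\e$, then \eqref{e.hol} follows from \eqref{e.slopes}. Otherwise consider the two horizontal segments that join the leaves at heights $0$ and $b$. Iterate them until the first one has length at least $\e^{1/4}$. Corresponding endpoints remain within $O(\sqrt\e)$ of each other, so the two images have the same length up to a factor $1+o(1)$. By bounded distortion near $K$, the expansions along the two segments also agree up to a factor $1+o(1)$. This proves \eqref{e.hol}.
\end{proof}

Let $s_\e<0$ be the point near $0$ at which $\abs{W'(s_\e)}=\e^{7/5}$. Then $s_\e\to0$ as $\e\to0$. For $s\in[s_\e,0]$ put
\[
g(\alpha,s)=-\e^{-3/2}\int_\R W'\big(s+\tfrac12\kappa(\alpha)\tau^2\big)\,d\tau,
\]
where $\kappa(\alpha)$ is the curvature of $\partial\B$ at $q(\alpha)$. We write $O_2(\e^\mu)$ for a function that is $O(\e^\mu)$ together with its derivatives of order at most two in $\alpha$, $s$ and $\log\e$.

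\begin{lem}\label{l.lens}
Let $\e$ be small and $s\in[s_\e,0]$. A particle that arrives along the line $(\alpha,b)$, with $b=\e(a+s)$, leaves along the line $P_\e(\alpha,b)=(\alpha+\theta,b+\beta)$, where
\begin{equation}\label{e.lens}
\theta=\e g+O_2(\e^{7/6}),\qquad \beta=O_2(\e^{7/6}),\qquad \e g=O_2(\e^{5/6}).
\end{equation}
Moreover, uniformly in $\alpha$:
\begin{enumerate}
\item[(i)] $s_\e<-\e^{1/12}$, and $g(\alpha,s_\e)\to\infty$ as $\e\to0$;
\item[(ii)] $0\le g\le2\abs s\abs{g_s}$ and $0\le-g_s\le2\abs s\,g_{ss}$;
\item[(iii)] $g+\abs{g_s}\le C_k\e^{-3/2}\abs s^k$ for every $k$.
\end{enumerate}
\end{lem}

\begin{proof}
For $s$ near $0$, the supremum of $\abs{W'}$ on $[s,\infty)$ is $\abs{W'(s)}$. The Landau--Kolmogorov inequalities on this half-line give
\[
\sup_{[s,\infty)}\abs{W^{(1+j)}}\le C_{j,k}\abs{W'(s)}^{1-j/k}\qquad(k>j).
\]
Take $k$ large. On the half-line where $\abs{W'}\le2\e^{7/5}$ we get $\abs{W^{(j)}}\le C\e^{27/20}$ for $j\le4$. The bound for $j=2$ shows that $\abs{W'}$ stays between $\frac12\e^{7/5}$ and $2\e^{7/5}$ within distance $c\e^{1/20}$ of $s_\e$. Hence $s_\e\le-c\e^{1/20}$ and $g(\alpha,s_\e)\ge c\e^{-3/40}$, which proves (i). We also obtain
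\begin{equation}\label{e.small}
\abs{W^{(j)}}\le\e^{4/3}\quad\text{on }[s_\e-\e^{1/4},\infty),\qquad 0\le j\le4 .
\end{equation}
This gives the last estimate in \eqref{e.lens}.

Put $\lambda=\sqrt\e$. Write the trajectory as
\[
q(\alpha)+\lambda\tau\,e(\alpha)+\e\big(a+s+z(\tau)\big)\nu(\alpha),\qquad \abs\tau\le\tau_0,
\]
where $\kappa_{\min}\tau_0^2=4$, and $z=z_\tau=0$ at $\tau=-\tau_0$. The function
\[
R(\tau,y)=\e^{-1}\rho\big(q(\alpha)+\lambda\tau e(\alpha)+\e(a+y)\nu(\alpha)\big)-a
\]
is smooth in all variables, including $\lambda$ at $0$, and equals $y+\frac12\kappa\tau^2+O(\lambda)$. Trajectories are geodesics of the metric $(1-2W)\abs{dq}^2$. In our variables the geodesic equation is
\[
z_{\tau\tau}=-\frac{W'(R)}{\e}\cdot\frac{(R_y-\e z_\tau R_\tau)(1+\e z_\tau^2)}{1-2W(R)},\qquad R=R(\tau,s+z).
\]
Suppose $\abs z\le\frac12\e^{1/4}$ and $\abs{z_\tau}\le1$. By \eqref{e.small}, the right side and its derivatives of order at most three in $z,z_\tau,\alpha,s,\log\e$ are then $O(\e^{1/3})$. So the solution stays in this region for $\abs\tau\le\tau_0$, and $z$ and $z_\tau$ are $O_2(\e^{1/3})$. Substituting this into the equation and using \eqref{e.small} again, we get
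\[
z_{\tau\tau}=-\e^{-1}W'\big(s+\tfrac12\kappa\tau^2\big)+O_2(\e^{2/3}).
\]
At $\tau=\pm\tau_0$ the particle is outside the support of the potential. Hence
\[
\theta=\arctan\big(\lambda z_\tau(\tau_0)\big)=\e g+O_2(\e^{7/6}).
\]
The outgoing line passes through the point of the trajectory with $\tau=\tau_0$, so
\[
\beta=\e z(\tau_0)-\lambda\tau_0\theta+O_2(\e^{5/3})=O_2(\e^{4/3}).
\]
This proves \eqref{e.lens}.

Near $0$ the derivatives $W',W'',W'''$ have the signs $-,+,-$. For $j=0,1,2$ it follows that
\[
(-1)^j\partial_s^jg=\e^{-3/2}\sqrt{2/\kappa}\int_s^0\abs{W^{(j+1)}(u)}\,(u-s)^{-1/2}\,du .
\]
For $j=0,1$, integration by parts turns this integral into $2\int_s^0\abs{W^{(j+2)}(u)}(u-s)^{1/2}\,du$. Since $u-s\le\abs s$, we obtain (ii). Finally (iii) holds because all derivatives of $W$ vanish at $0$.
\end{proof}

\subsubsection{The tangencies are quadratic}\label{s.order}

Let $x^\pm\in\mathcal C_\e^\pm$, and write $A^\pm$ for their leaves. Define the \emph{splitting function}
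\[
f(s,\e)=A^-(b,\e)+\theta-A^+(b+\beta,\e),\qquad b=\e(a+s),
\]
where $\theta$ and $\beta$ are evaluated at the line $(A^-(b,\e),b)$. Its zeros are the intersections of the stable leaf with the image of the unstable leaf under $P_\e$. We say that $x^-$ and $x^+$ are \emph{in contact} if $f(\cdot,\e)\ge0$ on $[s_\e,0]$, with equality at some point $s_*$.

Put $k=\partial_bA^--\partial_bA^+$. By \eqref{e.slopes}, $2/L\le k\le2L$. Lemmas \ref{l.leaves} and \ref{l.lens} give
\begin{align}
f_s&=\e\big(k+g_s+O(\e^{1/6})\big),\qquad f_{ss}=\e\big(g_{ss}+O(\e^{1/6})\big),\label{e.fs}\\
f(s,\e)-f(0,\e)&=\e\big(\bar ks+g+O(\e^{1/6})\big)\quad\text{for some }\bar k\in[2/L,2L].\label{e.f}
\end{align}

\begin{prop}\label{p.order}
Let $\e$ be small, and let $x^-$ and $x^+$ be in contact. Then $s_*\in(s_\e,0)$, and at $s_*$ we have
\[
f_s=0,\qquad f_{ss}>0,\qquad 0\le g\le6L\abs{s_*} .
\]
Moreover, for every $\mu>0$ there is $c_\mu>0$ such that $\abs{s_*}\ge c_\mu\e^\mu$.
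\end{prop}

\begin{proof}
At $s=-\e^{1/12}$ the right side of \eqref{e.f} is negative, by Lemma \ref{l.lens}(iii). Hence $f(0,\e)>0$. At $s=s_\e$ it is positive, by Lemma \ref{l.lens}(i), so $f(s_\e,\e)>0$. Thus $s_*$ is an interior minimum, and \eqref{e.fs} gives
\[
1/L\le-g_s\le3L\quad\text{at }s_* .
\]
By Lemma \ref{l.lens}(ii), $g\le6L\abs{s_*}$ and $g_{ss}\ge(2L\abs{s_*})^{-1}$. The latter tends to infinity as $\e\to0$, so $f_{ss}>0$. The lower bound on $\abs{s_*}$ follows from $\abs{g_s}\ge1/L$ and Lemma \ref{l.lens}(iii).
\end{proof}

\subsubsection{The tangencies unfold}\label{s.unfold}

We first compute how a leaf moves with $\e$. Let $y_0=F_\e^\pm(x,0)$ and $y_n=T_\e^ny_0$. Let $(m,1)$ be the vector at $(x,0)$ whose image $v_0$ under $DF^\pm_\e$ spans the stable direction, and put $v_n=DT_\e^nv_0$. Define the sign $\varsigma$ by $(F^\pm)^*\omega=\varsigma\,d\alpha\wedge db$, and set
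\begin{equation}\label{e.E}
E^\pm_\e(x)=am-\varsigma\sum_{n\ge0}\omega\big(X_\e(y_n),v_n\big).
\end{equation}
We use this formula for $\e>0$ with $x\in\mathcal C^\pm_\e$, and for $\e=0$ with $x\in Z$.

\begin{lem}\label{l.E}
\begin{enumerate}
\item For $x\in\mathcal C_\e^\pm$ we have $\partial_\e A_x^\pm+a\,\partial_bA^\pm_x=E^\pm_\e(x)$ at $b=0$.
\item The functions $E_0^\pm$ are well defined and continuous on $Z$.
\item There is $\mu_0>0$ such that $E_\e^\pm(x)=E_0^\pm(\alpha)+O(\e^{\mu_0})$ whenever $x\in\mathcal C^\pm_\e$, $\alpha\in Z$ and $\abs{x-\alpha}\le\sqrt\e$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Regard $y_n$ as a function of $(b,\e)$ along the continued leaf. Then $v_n=\partial_by_n$ decays exponentially, and $\partial_\e y_n$ is bounded. Since $T_\e$ preserves $\omega$,
\[
\omega(\partial_\e y_n,v_n)=\omega(\partial_\e y_{n-1},v_{n-1})+\omega(X_\e(y_n),v_n).
\]
For $n=0$ the same identity holds with $\varsigma\,\partial_\e A_x^\pm$ as the first term on the right. Sum over $n$, and note that $m=\partial_bA_x^\pm$.

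(2) By Lemma \ref{l.soft},
\[
\abs{\omega(X_0,v)}=\abs{\xi(\varphi)\cos\varphi\;d\varphi(v)}\le C\abs v
\]
on the whole interior of $M$. By (B1), $\abs{v_n}\le C\Lambda^{-n}$, locally uniformly on $Z$. So the series converges locally uniformly. Each point $y_n$ depends continuously on $x\in Z$. So does the stable direction, since it is the intersection of the nested preimages of the cone of decreasing vectors. Hence each term is continuous.

(3) On a compact neighborhood $K'\subset M^\circ$ of $K$, the map $T$ is smooth and $T_\e-T=O(\e)$ in $C^1$. Choose $c_1>0$ small and put $n_1=\lfloor c_1\abs{\log\e}\rfloor$. Up to time $n_1$, the $T_\e$-orbit of $F_\e^\pm(x,0)$ and the $T$-orbit of $F^\pm(\alpha,0)$ stay in $K'$. The two orbits, the derivatives of the iterates along them, and the inverses of these derivatives differ by at most $\e^{1/4}$.

Pull back the cone of decreasing vectors from time $n_1$ along each orbit. The two resulting cones are $O(\e^{1/4})$-close and contain the respective stable directions. Their openings are exponentially small in $n_1$. So the two values of $m$ differ by $O(\e^{c_2})$ for some $c_2\in(0,\frac14]$. If $c_3\in(0,c_1)$ is small enough, corresponding terms of \eqref{e.E} with $n\le c_3\abs{\log\e}$ differ by $O(\e^{c_2/2})$. In both series the remaining terms are bounded by a geometric progression, so their sum is at most a positive power of $\e$.
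\end{proof}

We can now choose $\alpha_0$ and $r_0$. The function $E=E_0^--E_0^+$ on $Z$ depends only on $Q$, $W$ and $a$.

\smallskip
\emph{Case I: $E$ is not identically zero.} Choose $\alpha_0\in Z$ with $E(\alpha_0)\ne0$. Take $r_0$ so small that $\abs E\ge e_0>0$ on $Z\cap[\alpha_0-3r_0,\alpha_0+3r_0]$.

\smallskip
\emph{Case II: $E$ is identically zero.} Choose any $\alpha_0\in Z$ and any small $r_0$.

\smallskip
The objects $\delta$, $K$, $L$ and $\mu_0$ are fixed after this choice. We may assume $\mu_0\le1/6$.

\begin{prop}\label{p.unfold}
If $\e$ is small and $x^-$ and $x^+$ are in contact, then $\partial_\e f(s_*,\e)\ne0$.
\end{prop}

\begin{proof}
Since $f(s_*,\e)=0$, we have $\abs{x^+-x^-}=O(\e^{5/6})$. Choose $\alpha\in Z$ within $\sqrt\e$ of both points. At fixed $(\alpha,s)$ we have $\partial_\e(\e g)=-g/2$. Differentiating $f$ at fixed $s$, and using Lemmas \ref{l.leaves}, \ref{l.lens} and \ref{l.E}, we obtain
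\[
\partial_\e f(s_*,\e)=E(\alpha)+ks_*-\tfrac12g+O(\e^{\mu_0}).
\]
In Case I, the terms after the first tend to zero with $\e$, by Proposition \ref{p.order}. So $\abs{\partial_\e f}\ge e_0/2$.

In Case II the first term vanishes, and the next two are nonpositive. Proposition \ref{p.order} with $\mu=\mu_0/2$ gives
\[
\partial_\e f(s_*,\e)\le-\tfrac2L\abs{s_*}+C\e^{\mu_0}\le-c\e^{\mu_0/2}+C\e^{\mu_0}<0 .\qedhere
\]
\end{proof}

\subsubsection{The tangencies exist}\label{s.exist}

Fix any $\e\in(0,\e_0)$. The argument has four steps.

\begin{enumerate}\itemsep0.3em
\item Extend the two families of leaves to foliations.
\item Express contact through a bi-Lipschitz map $\psi$ of the line.
\item Show that $\psi(\mathcal C_\e^-)$ meets $\mathcal C_\e^+$.
\item Approximate the resulting tangency by homoclinic ones.
\end{enumerate}

\begin{proof}[Step (1)]
For $\abs b\le\sqrt\e$ and $x\in\mathcal C_\e^\pm$, put $h_b^\pm(x)=A_x^\pm(b,\e)$. Extend $h_b^\pm$ to $\R$ so that it is affine on each bounded gap of $\mathcal C_\e^\pm$ and has slope $1$ on the two unbounded gaps. By Lemma \ref{l.leaves}, $h^\pm_b$ is a homeomorphism whose difference quotients lie in $[\frac12,2]$. It is $L$-Lipschitz in $b$, and $h_0^\pm=\mathrm{id}$.

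Put $\pi(\alpha,b)=(h_b^+)^{-1}(\alpha)$. The difference quotients of $\pi$ in $\alpha$ lie in $[\frac12,2]$, and $\pi$ is $2L$-Lipschitz in $b$.
\end{proof}

\begin{proof}[Step (2)]
For $s\in[s_\e,0]$ and $b=\e(a+s)$, define
\[
\psi_s(x)=\pi\big(P_\e(h_b^-(x),b)\big),\qquad \psi(x)=\min_{s\in[s_\e,0]}\psi_s(x).
\]
By \eqref{e.lens}, the derivatives of $\theta$ and $\beta$ in $\alpha$ are $O(\e^{5/6})$. Hence the difference quotients of each $\psi_s$ lie in $[\frac18,8]$. This property passes to the minimum $\psi$. We also have $\psi(x)=x+O(\e^{5/6})$.

For $x^+\in\mathcal C^+_\e$, the number $\pi(\alpha,b)-x^+$ has the same sign as $\alpha-A^+_{x^+}(b,\e)$. Therefore, if $x^-\in\mathcal C_\e^-$ and $x^+=\psi(x^-)\in\mathcal C_\e^+$, then $x^-$ and $x^+$ are in contact.
\end{proof}

\begin{proof}[Step (3)]
Call $(x,r)$ \emph{linked} if $(x,r)$ is $-$-good and $(\psi(x),r)$ is $+$-good. By Proposition \ref{p.thick}(1), the pair $(\alpha_0,r_0)$ is linked.

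Suppose that $(x,r)$ is linked, and consider the points $(x',t)$ of the rectangle
\[
[x-r/8,x+r/8]\times[1,\Theta+1].
\]
This rectangle has area $r\Theta/4$, and $\abs{\psi(x')-\psi(x)}\le r$ on it. By Proposition \ref{p.thick}(2), the pair $(x',re^{-t})$ is $-$-good outside a set of area $r\Theta/40$. Since $\psi^{-1}$ is $8$-Lipschitz, the pair $(\psi(x'),re^{-t})$ is $+$-good outside a set of area $8r\Theta/40$. As $9/40<1/4$, there is a linked pair $(x',r')$ with $\abs{x'-x}\le r/8$ and $r'\le r/e$.

Repeating this gives linked pairs $(x_j,r_j)$ with $r_j\to0$ and with $x_j$ converging to a point $x^-$. By Proposition \ref{p.thick}(3), $x_j$ is within $r_j$ of $\mathcal C^-_\e$, and $\psi(x_j)$ is within $r_j$ of $\mathcal C_\e^+$. Both sets are closed. Hence $x^-\in\mathcal C_\e^-$ and $x^+=\psi(x^-)\in\mathcal C^+_\e$.
\end{proof}

\begin{proof}[Step (4)]
By Propositions \ref{p.order} and \ref{p.unfold}, the splitting function of $x^-$ and $x^+$ satisfies
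\[
f=f_s=0,\qquad f_{ss}\ne0,\qquad \partial_\e f\ne0
\]
at $(s_*,\e)$. So this point is a nondegenerate zero of the map $(f,f_s)$.

By the definition of $\mathcal C_\e^\pm$, there are points $x^\pm_j\to x^\pm$ of $\mathcal C_\e^\pm$ such that the orbits of $F_\e^\pm(x_j^\pm,0)$ converge to $\gamma_\e$. The orbit $\gamma_\e$ coincides with its time reversal, because $\gamma_0$ does and the continuation is unique. Thus the leaf of $x^+_j$ lies in the stable manifold of $\gamma_\e$, and the leaf of $x_j^-$ lies in its unstable manifold. The same holds for the continuations of these leaves.

By Lemma \ref{l.leaves}, the corresponding splitting functions $f_j$ converge to $f$ in $C^2$ near $(s_*,\e)$. For large $j$ there are therefore points $(s_j,\e_j)\to(s_*,\e)$ at which
\[
f_j=\partial_sf_j=0,\qquad \partial_s^2f_j\ne0,\qquad \partial_\e f_j\ne0 .
\]
This says that $\gamma_{\e_j}$ has a quadratic homoclinic tangency that unfolds with nonzero speed. Since $\e\in(0,\e_0)$ was arbitrary, Theorem \ref{t.main}(1) follows.
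\end{proof}

\subsection{Proof of Theorem \ref{t.main}, (2) and (3), and of Corollary \ref{c.disks}}

The \emph{homoclinic class} of a saddle is the closure of its transversal homoclinic orbits. As in \cite{Ye}, we conclude with the conservative Newhouse theorem.

\begin{thm}[Duarte \cite{Du}, Gorodetski {\cite[Theorem 4]{Go}}]\label{t.DG}
Let $G_\mu$ be a $C^\infty$ family of area-preserving surface diffeomorphisms with a periodic saddle $p_\mu$. Suppose that $p_0$ has a quadratic homoclinic tangency that unfolds with nonzero speed. Then there are an open set $\mathcal U$ of parameters, with $0\in\overline{\mathcal U}$, and a residual subset of $\mathcal U$ on which the following holds. The homoclinic class of $p_\mu$ is accumulated by generic elliptic periodic points, and it contains hyperbolic sets of Hausdorff dimension arbitrarily close to two.
\end{thm}

The orbits in this theorem are constructed in a small neighborhood of the saddle and of the orbit of tangency. It therefore applies to the Poincar\'e map of the soft billiard along a homoclinic loop. We take the sections where the potential vanishes, so that the area form does not depend on $\e$.

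Apply Theorem \ref{t.DG} at each parameter given by Theorem \ref{t.main}(1). The resulting open sets have a union that is dense in $(0,\e_0)$, and countably many of them cover this union. Hence the conclusions of Theorem \ref{t.DG} hold for a residual set of $\e\in(0,\e_0)$. The flow direction adds one to the Hausdorff dimension, which proves (3).

A generic elliptic orbit persists under small changes of $\e$. So the parameters with such an orbit form an open set, which is dense by (3). The islands around the orbit are invariant and have arbitrarily small positive volume, so the flow is not ergodic. This proves (2).

For Corollary \ref{c.disks}, put $q=q_1-q_2$. At zero total momentum, and after a constant change of time, $q$ moves according to \eqref{e.H} on the table with one circular scatterer of radius $R$. This soft billiard is a measure-preserving factor of the two-particle motion. A flow with a non-ergodic factor is not ergodic, so the corollary follows from Theorem \ref{t.main}(2).\qed

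\end{document}
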